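\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Poi}{\mathrm{Poi}}
\newcommand{\Regret}{\mathsf{Regret}}
\newcommand{\Rev}{\mathsf{Rev}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\indc}[1]{\mathbf 1_{\{#1\}}}
\newcommand{\vX}{\bm X}
\newcommand{\vx}{\bm x}
\newcommand{\ve}{\bm e}
\newcommand{\vf}{\bm f}
\newcommand{\vtheta}{\bm\theta}
\newcommand{\eps}{\varepsilon}
\renewcommand{\hat}{\widehat}
\renewcommand{\tilde}{\widetilde}

\title{Empirical Bayes via time reversal and least squares:\\ the Poisson model with Markov priors}
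\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study empirical Bayes estimation of a high-dimensional vector of Poisson means. Known guarantees for general priors require a sample exponential in the dimension. A hidden Markov prior reduces the sample size, but learning such a model is believed to be computationally intractable in the worst case. We show that detailed balance removes this obstacle. For every prior driven by a stationary reversible Markov chain, one estimator attains regret $\eps$ with sample size and running time polynomial in the dimension, the range of the means, $1/\eps$, and the trace norm of the transition operator, which is at most the number of states. No rank, separation, identifiability or mixing condition is imposed. With finitely many states, a single observed sequence suffices to compete with the Bayes smoother; without reversibility, the same guarantee would give an efficient algorithm for noisy parities. Both upper bounds follow from a general theorem: \emph{every stationary reversible hidden Markov model can be learned in total variation in polynomial time from passive samples.} The proof combines reflection positivity with a least squares filter whose dual variables supply the statistics that the filter is missing.
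\end{abstract}

\tableofcontents

\section{Introduction}

Empirical Bayes seeks to match the Bayes rule of an unknown prior by learning from the noisy observations themselves \cite{Rob56}. In the multivariate Poisson model, a vector $\vtheta\in[0,h]^d$ is drawn from a prior $\pi$, and we observe conditionally independent counts $X_t\sim\Poi(\theta_t)$, $t=1,\dots,d$. Let $p_\pi$ be the law of $\vX=(X_1,\dots,X_d)$. The posterior mean $\vf^*$ has coordinates
\begin{equation}\label{eq:bayes}
f^*_t(\vx)=(x_t+1)\frac{p_\pi(\vx+\ve_t)}{p_\pi(\vx)}.
\end{equation}
A rule $\hat\vf$ built from $n$ independent draws of $p_\pi$ is judged on a fresh pair $(\vtheta,\vX)$ by its \emph{regret}
\[
\Regret_\pi(\hat\vf)=\EE\|\hat\vf(\vX)-\vtheta\|^2-\EE\|\vf^*(\vX)-\vtheta\|^2=\EE\|\hat\vf(\vX)-\vf^*(\vX)\|^2 .
\]

For $d=1$ the optimal regret is known \cite{PW21}. Jana, Polyanskiy, Teh and Wu \cite{JPTW23} attained it by empirical risk minimization (ERM) over monotone rules. Their method runs in polynomial time in every dimension, but its regret bound, $\frac dn\,O(\max\{1,h\})^{d+2}(\frac{\log n}{\log\log n})^{d+1}$, is informative only when $n$ is exponential in $d$. They point to high-dimensional problems, for which no feasible method was available, as the next challenge. This raises the question:
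\begin{quote}\it
For which nonparametric classes of dependent priors can the Bayes rule be learned with sample size and running time both polynomial in the dimension?
\end{quote}

The classical model of dependence among means is a hidden Markov chain. Here both of the usual strategies run into difficulty. Estimating the prior ($g$-modeling) means fitting a hidden Markov model (HMM). Polynomial-time algorithms for this need the hidden state to be well identified by a short stretch of data \cite{MR06,HKZ12,SKLV17}, and without such a condition the problem is at least as hard as learning parities with noise \cite{MR06}. Estimating $p_\pi$ by counting patterns in a window ($f$-modeling), or applying ERM to windows, needs no such condition, but the required sample size is exponential in the window length.

\subsection{Empirical Bayes via time reversal}

We assume only that the hidden chain is in detailed balance. Let $(Z_t)_{t\in\ZZ}$ be a stationary reversible Markov chain on a standard Borel space, with stationary law $\mu$. Its transition operator $Q$ is a self-adjoint contraction of $L^2(\mu)$. We measure its size by the trace norm $\|Q\|_{\rm tr}=\sum_j|\lambda_j|$, the sum of the absolute values of its eigenvalues, taken to be infinite if $Q$ is not compact. Given the chain, the means are drawn independently as $\theta_t\sim G_{Z_t}$, where the $G_z$ are arbitrary laws on $[0,h]$. Let $\Rev_d(K,h)$ be the class of priors of $(\theta_1,\dots,\theta_d)$ that arise in this way with $\|Q\|_{\rm tr}\le K$. The state space, $Q$ and the $G_z$ are all unknown. Table~\ref{tab:ex} lists examples.

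\begin{table}[h]\centering
\begin{tabular}{|l|c|}\hline
Hidden chain & $\|Q\|_{\rm tr}$\\\hline
One state (iid means with an arbitrary law) & $1$\\
$k$ states in detailed balance (birth--death, walk on a weighted graph) & $\le k$\\
Gaussian autoregression with coefficient $a$ & $1/(1-|a|)$\\
Reversible diffusion with generator $\mathcal L$, sampled at spacing $u$ & $\operatorname{tr}e^{u\mathcal L}$\\
Mixture of reversible chains $Q_1,Q_2,\dots$ & $\sum_i\|Q_i\|_{\rm tr}$\\\hline
\end{tabular}
\caption{Examples of reversible priors. The laws $G_z$ are unrestricted.}\label{tab:ex}
\end{table}

Like ERM, our method never estimates the prior. It has three ingredients.
\begin{enumerate}
\item \emph{Reflection.} Given $Z_0$, the future and the reversed past are independent and identically distributed. Evaluating a statistic on both and multiplying the results therefore estimates the squared norm of its conditional mean given $Z_0$. The geometry of the hidden space $L^2(\mu)$ is thus observable, even if the states are not identifiable.
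\item \emph{Least squares.} We represent the filter in the span of the conditional means of a short list of statistics. Iterating estimated transition operators can amplify errors exponentially. Instead we fit the whole trajectory of the filter by ridge regression. When the fit is good, its errors propagate through the true dynamics, which are stable.
\item \emph{Duality.} When the fit is often bad, the optimality conditions of the regression produce a new statistic that is not represented by the list. Adding it doubles a determinant, which can happen only polynomially many times.
\end{enumerate}

\subsection{Regret guarantees}

Throughout, $K,h\ge1$ and $\eps\in(0,1/2)$ are given to the algorithms, and $C$ denotes an absolute constant that may change from one occurrence to the next.

\begin{theorem}[Polynomial-time empirical Bayes]\label{thm:eb}
There is an estimator $\hat\vf$, with values in $[0,h]^d$, that uses $n\le(Khd/\eps)^C$ training vectors, is computed and evaluated in time $(Khd/\eps)^C$, and satisfies
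\[
\sup_{\pi\in\Rev_d(K,h)}\Regret_\pi(\hat\vf)\le\eps .
\]
\end{theorem}

The regret here is summed over all $d$ coordinates. For regret per coordinate, no training sample is needed at all.

\begin{theorem}[A single sequence]\label{thm:single}
Let $d\ge(kh/\eps)^C$. There is an estimator $\hat\vtheta$, computed from the single vector $\vX$ in time $d\,(kh/\eps)^C$, such that for every prior driven by a stationary reversible chain with at most $k$ states,
\[
\frac1d\,\EE\|\hat\vtheta-\vtheta\|^2\le\frac1d\,\EE\|\vf^*(\vX)-\vtheta\|^2+\eps .
\]
\end{theorem}

The oracle in Theorem~\ref{thm:single} knows the prior and sees the entire sequence. The chain may mix arbitrarily slowly or be reducible. Under a standard hardness assumption, reversibility cannot be dropped.

\begin{proposition}\label{prop:hard}
Suppose that the conclusion of Theorem~\ref{thm:single} held for all stationary $k$-state chains, reversible or not. Then a randomized algorithm running in time polynomial in $q$ would distinguish, with constant advantage, uniform examples in $\{0,1\}^q$ labeled by an unknown parity with noise rate $1/4$ from examples with uniformly random labels.
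\end{proposition}

\subsection{General hidden Markov models}

The Poisson distribution plays no role in the main step. Let $\Sigma$ be an alphabet of size $L\ge2$. Given the chain, let $Y_t\in\Sigma$ be independent with $\PP[Y_t=y\mid Z]=O_y(Z_t)$, where the functions $O_y$ are arbitrary and unknown.

\begin{theorem}[Learning reversible HMMs]\label{thm:hmm}
Let the hidden chain be stationary and reversible with $\|Q\|_{\rm tr}\le K$, and let $P$ be the law of $(Y_1,\dots,Y_d)$. There is an algorithm that uses $(KLd/\eps)^C$ independent samples from $P$, runs in time $(KLd/\eps)^C$, and returns a function $\tilde P:\Sigma^d\to\RR_+$ such that $\|\tilde P-P\|_1\le\eps$ with probability at least $1-\eps$. The function $\tilde P$ can be evaluated in time $(KLd/\eps)^C$.
\end{theorem}

To our knowledge, no polynomial-time algorithm was known even for reversible chains with $k$ states.

\begin{remark}[Time complexity]
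Time counts arithmetic operations on real numbers, with matrix square roots and random draws allowed. Our exponents are large and not optimized. The theorems establish polynomial-time learnability; they do not give a minimax rate in $n$. The output is a probability model for the observations and need not be an HMM.
\end{remark}

\begin{remark}[Comparison with window methods]
For a $k$-state HMM, a window of length $(\log k)/\eps$ suffices to predict the next symbol with excess log loss $\eps$. This gives an algorithm of cost $L^{O((\log k)/\eps)}$, and under a conjecture on refuting random constraint satisfaction problems this form of dependence is unavoidable for general HMMs over large alphabets \cite{SKLV18}. Theorem~\ref{thm:hmm} shows that for reversible chains the cost of a window is polynomial in its length.
\end{remark}

\subsection{Related work}

Regret in fixed dimension has been studied intensively, both for Poisson means \cite{PW21,JPTW23,KPT26,FF26} and for Gaussian means \cite{CW26,HM26}. Recent work allows correlated noise \cite{HZ26} or a regression design \cite{FSWW26}, while the prior remains a product measure. In high dimensions, efficient or quasi-polynomial algorithms are known for Gaussian mixtures whose prior has few atoms or a small covering number \cite{DK24,GKL24}. A Markov prior typically has entropy linear in $d$ and lies outside that setting. Dependence among the means is the subject of the extended compound decision problem \cite{GH69} and of universal denoising \cite{WOSVW05}, both based on windows. Nonparametric smoothing for HMMs is analyzed in \cite{DGL17} under rank and mixing conditions.

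Spectral algorithms learn HMMs whose transition and emission matrices are well conditioned \cite{MR06,HKZ12}. Extensions to more states than symbols use windows of logarithmic length under further assumptions \cite{SKLV17}. Optimal prediction without mixing is obtained in \cite{HJW24}, in time polynomial only for a bounded number of states. The results closest to Theorem~\ref{thm:hmm} change the access model. Mahajan, Kakade, Krishnamurthy and Zhang \cite{MKKZ23}, and in full generality Liu and Moitra \cite{LM25}, learn HMMs from queries to the conditional law of the future given a history chosen by the learner. We use passive samples only.

Several of our tools are borrowed. Representing a state through tests and growing the list of tests go back to \cite{Ang87,LSS01}, and the operator notation to \cite{Jae00}. The reflection identity is the reflection positivity of \cite{OS73}. Convex programs solved at prediction time are used to keep coefficients bounded in the query algorithms of \cite{LM25,GLS25}, and the determinant argument is the elliptical potential of \cite{APS11}. Proposition~\ref{prop:hard} adapts the reduction of \cite{MR06}. The main new step is Lemma~\ref{lmm:dual}, which turns a failed fit into an observable test without assuming that the current model is accurate.

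Section~\ref{sec:hmm} describes the algorithm and proves Theorem~\ref{thm:hmm}. Section~\ref{sec:regret} derives Theorems~\ref{thm:eb} and~\ref{thm:single}. The appendices contain the auxiliary lemmas and the proof of Proposition~\ref{prop:hard}.

\section{Learning guarantees for the least squares filter via duality}\label{sec:hmm}

\subsection{The algorithm}

If $d\le4$, empirical frequencies prove Theorem~\ref{thm:hmm}. Otherwise write $d=2T+3$ or $d=2T+4$ with $T\ge1$. We use $P(x)$ for the probability of a string $x$ of any length. Let $H=L^2(\mu)$, with inner product $\ip\cdot\cdot$ and norm $\|\cdot\|$. Euclidean norms are written $|\cdot|$.

Let $D_y$ be multiplication by $O_y$ on $H$. For $x=(x_1,\dots,x_t)$ put
\[
M_y=QD_y,\qquad M_x=M_{x_t}\cdots M_{x_1},\qquad m(x)=M_x1 .
\]
Each $M_y$ is a contraction. By reversibility and the Markov property,
\begin{equation}\label{eq:m}
m(x)=\PP[(Y_{-t},\dots,Y_{-1})=x\mid Z_0]=\PP[(Y_t,\dots,Y_1)=x\mid Z_0],\qquad P(x)=\ip1{m(x)} .
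\end{equation}

A \emph{test} of length $t$ is a bounded, possibly randomized, procedure $g$ that maps $\Sigma^t$ to $\RR$. Its \emph{signal} is
\[
a(g)=\sum_{x\in\Sigma^t}\EE[g(x)]\,m(x)\in H .
\]
The test $(x,y')\mapsto g(x)\indc{y'=y}$ has length $t+1$ and signal $M_ya(g)$. We write $\EE g^2$ for $\EE\,g(Y_1,\dots,Y_t)^2$.

\begin{lemma}[Reflection]\label{lmm:reflect}
For tests $g,g'$ of lengths $t,t'$, run with independent randomness,
\[
\ip{a(g)}{a(g')}=\EE\big[g(Y_{-t},\dots,Y_{-1})\,g'(Y_{t'},\dots,Y_1)\big].
\]
If $\EE g^2\le1$, then $a(g)=Qv$ for some $v$ with $\|v\|\le1$.
\end{lemma}
\begin{proof}
Given $Z_0$, the two factors are independent, and by \eqref{eq:m} their means are $a(g)$ and $a(g')$. For the second claim take $v=\EE[g(Y_{-t},\dots,Y_{-1})\mid Z_{-1}]$.
\end{proof}

Since $d\ge2T+3$, inner products between signals of tests of length at most $T+1$ can be estimated from samples of $P$. The next lemma, proved in Appendix~\ref{app:tech}, expresses the stability of the true dynamics.

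\begin{lemma}\label{lmm:stable}
For every $t\ge0$ and $S\subseteq\Sigma^t$,
\[
\sum_{x\in\Sigma^t}\|M_x\|_{\rm op}\le LK^2,\qquad \sum_{x\in S}\|m(x)\|\le K\sqrt{P(S)} .
\]
\end{lemma}

The algorithm has parameters $\gamma\in(0,1/L)$ and $\eta,\tau,\xi\in(0,1)$, with
\[
B=\eta\gamma/\tau\ge1 .
\]
It maintains a list $g_1,\dots,g_r$ of tests of length at most $T$. Initially $r=1$ and $g_1\equiv1$ has length zero. Let $A:\RR^r\to H$ have columns $a(g_1),\dots,a(g_r)$, and define
\[
\Lambda=AA^*+\tau^2I,\qquad \|v\|_\Lambda^2=\ip v{\Lambda^{-1}v}.
\]
A small value of $\|v\|_\Lambda$ means that $v$ is close to a combination of the columns of $A$ with small coefficients. Each round has four steps, and every estimate uses fresh samples.

\paragraph{Step 1: the Gram matrix.}
Let $\Phi=[A,(M_yA)_{y\in\Sigma}]:\RR^{(L+1)r}\to H$ and $\Gamma=\Phi^*\Phi$. Using Lemma~\ref{lmm:reflect}, estimate $\Gamma$ by a symmetric matrix to within $\xi/2$ in operator norm, and add $\frac\xi2I$. The result satisfies
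\begin{equation}\label{eq:gram}
\Gamma\preceq\hat\Gamma\preceq\Gamma+\xi I .
\end{equation}

\paragraph{Step 2: the filter.}
We define conditional probabilities $\hat p(y\mid x)\ge\gamma$ by induction on the length $t$ of $x$. Suppose that $\kappa_s=\hat p(x_s\mid x_1,\dots,x_{s-1})$ is defined for $s\le t$, and put $\hat p(x)=\kappa_1\cdots\kappa_t$. For a sequence $c=(c_0,\dots,c_t)$ in $\RR^r$, let $\rho_s(c)\in\RR^{(L+1)r}$ have $c_s$ in its first block, $-c_{s-1}/\kappa_s$ in the block indexed by $x_s$, and zeros elsewhere. Thus
\begin{equation}\label{eq:resid}
\Phi\rho_s(c)=Ac_s-\kappa_s^{-1}M_{x_s}Ac_{s-1}.
\end{equation}
Define the bilinear form
\[
\mathsf J_x(c,c')=\frac1{\eta^2}\sum_{s=1}^t\rho_s(c)^\top\hat\Gamma\rho_s(c')+\frac1{B^2}\sum_{s=1}^tc_s^\top c'_s .
\]
Let $c(x)$ be the unique minimizer of $\mathsf J_x(c,c)$ subject to $c_0=(1,0,\dots,0)^\top$, so that $Ac_0=1$. Let $V(x)$ be the minimum value. We call $x$ \emph{cheap} if $V(x)\le1$, and \emph{expensive} otherwise. Every prefix of a cheap string is cheap.

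Each number $\ip1{M_yAc_t(x)}$ is a linear function of the first row of $\Gamma$. Let $\hat q_y(x)$ be the same function of the first row of $\hat\Gamma$, and set
\[
\hat p(y\mid x)=\gamma+(1-L\gamma)\frac{\hat q_y(x)_+}{\sum_{y'}\hat q_{y'}(x)_+}.
\]
The fraction is read as $1/L$ when its denominator vanishes. This defines a distribution $\hat p$ on $\Sigma^T$, which can be evaluated and sampled by solving $T$ least squares problems.

\paragraph{Step 3: the candidates.}
For $x\in\Sigma^T$ let $c=c(x)$, $\zeta_s=\hat\Gamma^{1/2}\rho_s(c)$ and $\omega=\indc{V(x)>1}/V(x)$, with $\omega=0$ on cheap strings. Let $\Psi(x)\in\RR^N$ list the coordinates of the following vectors. Each coordinate $j$ is assigned a \emph{cut} $s_j$.
\begin{align*}
\text{(i)}\quad&\omega c_s/B, &&1\le s\le T, &&\text{with cut }s;\\
\text{(ii)}\quad&\omega\zeta_s/\eta, &&1\le s\le T, &&\text{with cut }s;\\
\text{(iii)}\quad&(\gamma/\kappa_s)\indc{x_s=y}\,\omega\zeta_s/\eta, &&2\le s\le T,\ y\in\Sigma, &&\text{with cut }s-1.
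\end{align*}
The squared norms in (i) and (ii) sum to $\omega^2V\le1$, and those in (iii) sum to no more than those in (ii). Hence
\begin{equation}\label{eq:psi}
|\Psi(x)|^2\le2,\qquad N\le3L^2rT .
\end{equation}
Let $\psi_j$ be the test of length $s_j$ that completes its input to a string $x\in\Sigma^T$ by sampling from the conditionals of $\hat p$, and returns $\Psi_j(x)$. From data, find numbers $\nu_j>0$ with
\begin{equation}\label{eq:nu}
\EE\psi_j^2+1/N\le\nu_j^2\le\EE\psi_j^2+2/N .
\end{equation}
The \emph{candidates} are the tests $\psi_j/\nu_j$. Each has second moment at most $1$ and is bounded by $\sqrt{2N}$.

\paragraph{Step 4: the update.}
Estimate $\|a(\psi_j/\nu_j)\|_\Lambda^2$ to within $1$ for every $j$, using Lemma~\ref{lmm:reflect} and the identity
\begin{equation}\label{eq:woodbury}
\|v\|_\Lambda^2=\tau^{-2}\big(\|v\|^2-(A^*v)^\top(A^*A+\tau^2I)^{-1}A^*v\big).
\end{equation}
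If some estimate exceeds $2$, append one such candidate to the list and begin a new round. Otherwise stop.

\begin{remark}\label{rmk:eval}
A candidate is specified by the numerical matrix $\hat\Gamma$ of its round, its index $j$ and $\nu_j$. Running it does not call earlier tests, so evaluation times do not compound across rounds.
\end{remark}

In Sections~\ref{sec:primal} and~\ref{sec:dual} we assume that all estimates have the stated accuracy.

\subsection{Error bounds via the cost of the fit}\label{sec:primal}

For $x\in\Sigma^t$ let $\hat m(x)=\hat p(x)Ac_t(x)$ if $x$ is cheap, and $\hat m(x)=0$ otherwise. Let $\mathcal E\subseteq\Sigma^T$ be the set of expensive strings.

\begin{lemma}\label{lmm:primal}
Put $\delta_0=TLK^2\eta$. In every round and for every $t\le T$,
\begin{align}
\sum_{x\in\Sigma^t\ {\rm cheap}}\|\hat m(x)-m(x)\|&\le\delta_0,\label{eq:track}\\
P(\mathcal E)&\le\hat p(\mathcal E)+T(\delta_0+L\xi B+L\gamma).\label{eq:transfer}
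\end{align}
\end{lemma}
\begin{proof}
Let $x\in\Sigma^t$ be cheap. By \eqref{eq:gram}, the vectors $\Phi\rho_s(c(x))$ have norm at most $\eta$. Unrolling \eqref{eq:resid} gives
\[
\hat m(x)-m(x)=\sum_{s=1}^t\hat p(x_1,\dots,x_s)\,M_{(x_{s+1},\dots,x_t)}\,\Phi\rho_s(c(x)).
\]
The residual at time $s$ may depend on later symbols, so we bound each term through the operator norm. The sum of $\hat p(x_1,\dots,x_s)$ over prefixes is $1$, and Lemma~\ref{lmm:stable} bounds the sum over suffixes. This proves \eqref{eq:track}.

For $v\in H$ we have $\sum_y|\ip1{M_yv}|=\sum_y|\ip{O_y}v|\le\|v\|$. For cheap $x$ we have $|c_t(x)|\le B$, so $\hat q_y(x)$ is within $\xi B$ of $\ip1{M_yAc_t(x)}$. Therefore
\[
\sum_{x\in\Sigma^t\ {\rm cheap}}\ \sum_y|\hat p(x)\hat q_y(x)-P(x,y)|\le\delta_0+L\xi B .
\]
For a real vector $u$ and a nonzero nonnegative vector $u'$, the total variation distance between the normalizations of $u_+$ and $u'$ is at most $\|u-u'\|_1/\|u'\|_1$. If $u_+=0$, this bound is at least $1$ and holds for any choice of normalization. Consequently
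\[
\sum_{x\in\Sigma^t\ {\rm cheap}}P(x)\,\mathrm{TV}\big(\hat p(\cdot\mid x),P(\cdot\mid x)\big)\le\delta_0+L\xi B+L\gamma .
\]
Generate strings from $P$ and $\hat p$ one symbol at a time, coupled maximally for as long as they agree. The probability that they first disagree just after a cheap prefix is at most $T(\delta_0+L\xi B+L\gamma)$. Outside this event, they either agree throughout or share an expensive prefix. In both cases, if the first string is expensive then so is the second. This proves \eqref{eq:transfer}.
\end{proof}

\subsection{Controlling the cost}\label{sec:dual}

It remains to show that expensive strings are rare when the algorithm stops, and that it stops soon.

\begin{lemma}\label{lmm:dual}
If $\|a(\psi_j/\nu_j)\|_\Lambda\le2$ for all $j$, then
\[
\hat p(\mathcal E)\le\frac{7LT\sqrt r}{B}+\frac{2TK\sqrt\xi}{\eta\gamma\tau}.
\]
\end{lemma}
\begin{proof}
All expectations in this proof, apart from $\EE\psi_j^2$, are over $x\sim\hat p$ on $\Sigma^T$. Define
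\[
b_s=\frac{m(x_1,\dots,x_s)}{\hat p(x_1,\dots,x_s)},\qquad\text{so that}\qquad b_0=1,\quad b_s=\kappa_s^{-1}M_{x_s}b_{s-1}.
\]
Conditioning on the first $s_j$ symbols cancels the denominator, and gives
\begin{equation}\label{eq:key}
\EE[\Psi_j(x)\,b_{s_j}]=a(\psi_j).
\end{equation}
This identity is exact whether or not $\hat p$ is close to $P$.

\paragraph{A comparison trajectory.}
Consider the linear maps $F=A^*\Lambda^{-1}$ and $E=\tau^2\Lambda^{-1}$. For every $v\in H$,
\begin{equation}\label{eq:ridge}
v=AFv+Ev,\qquad |Fv|^2+\tau^{-2}\|Ev\|^2=\|v\|_\Lambda^2\le\tau^{-2}\|v\|^2 .
\end{equation}
Let $c=c(x)$, $c'_0=c_0$, and $c'_s=Fb_s$ for $s\ge1$. Since $b_s$ follows the exact recursion, \eqref{eq:resid} gives
\[
\Phi\rho_s(c')=-Eb_s+\indc{s\ge2}\,\kappa_s^{-1}M_{x_s}Eb_{s-1}.
\]
First-order optimality of $c$ says that $\mathsf J_x(c,c'-c)=0$, that is, $V(x)=\mathsf J_x(c,c')$.

Write $\hat\Gamma=\Gamma+\Delta$ with $0\preceq\Delta\preceq\xi I$. As $\Phi^*\Phi\preceq\hat\Gamma$, there is a contraction $U:\RR^{(L+1)r}\to H$, not depending on $x$, with $\Phi=U\hat\Gamma^{1/2}$. In particular $\Phi\rho_s(c)=U\zeta_s$. Multiplying the identity for $V(x)$ by $\omega$, we obtain
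\begin{align}
\indc{x\in\mathcal E}={}&\frac1B\sum_{s=1}^T\Big(\frac{\omega c_s}B\Big)^{\!\top}Fb_s-\frac1\eta\sum_{s=1}^T\Big\langle U\frac{\omega\zeta_s}\eta,\,Eb_s\Big\rangle\nonumber\\
&+\frac1{\eta\gamma}\sum_{s=2}^T\sum_y\Big\langle U\frac{\gamma\indc{x_s=y}\,\omega\zeta_s}{\kappa_s\eta},\,M_yEb_{s-1}\Big\rangle+\frac\omega{\eta^2}\sum_{s=1}^T\rho_s(c)^\top\Delta\rho_s(c').\label{eq:expand}
\end{align}

\paragraph{The first three terms.}
Expanded in coordinates, these terms equal $\sum_j\Psi_j(x)\,\ell_j(b_{s_j})$, where each $\ell_j$ is a linear functional on $H$ that does not depend on $x$. By \eqref{eq:ridge} and $\tau/\eta\le\tau/(\eta\gamma)=1/B$, each satisfies $|\ell_j(v)|\le\|v\|_\Lambda/B$. By \eqref{eq:key} and the hypothesis, the expectation of the three terms is
\[
\sum_j\ell_j(a(\psi_j))\le\frac2B\sum_j\nu_j .
\]
Tests with the same cut complete their input in the same way. So \eqref{eq:psi} gives $\sum_j\EE\psi_j^2\le2T$, and \eqref{eq:nu} gives $\sum_j\nu_j^2\le4T$. By Cauchy--Schwarz, $2\sum_j\nu_j\le4\sqrt{TN}\le7LT\sqrt r$.

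\paragraph{The last term.}
Since $\Delta\preceq\hat\Gamma$ and $\Delta\preceq\xi I$,
\[
|\rho_s(c)^\top\Delta\rho_s(c')|\le\eta\sqrt{V}\cdot\sqrt\xi\,\big(|c'_s|+|c'_{s-1}|/\gamma\big).
\]
By \eqref{eq:ridge} and Lemma~\ref{lmm:stable}, $\EE|c'_s|\le\tau^{-1}\sum_{x\in\Sigma^s}\|m(x)\|\le K/\tau$, and this bound also holds for $s=0$. As $\omega\sqrt V\le1$, the last term of \eqref{eq:expand} has expectation at most $2TK\sqrt\xi/(\eta\gamma\tau)$. Adding the two bounds finishes the proof.
\end{proof}

\begin{lemma}\label{lmm:rounds}
The list never has more than $r_{\max}=C(K/\tau)\log(eK/\tau)$ tests.
\end{lemma}
\begin{proof}
An appended signal $v$ has $\|v\|_\Lambda^2>1$. Appending it multiplies $\det(I+\tau^{-2}A^*A)$ by $1+\|v\|_\Lambda^2$, so this determinant is at least $2^r$.

Let $\Pi$ be the spectral projection of $Q$ onto the eigenvalues of absolute value greater than $\tau/2$. Its rank is at most $2K/\tau$. By Lemma~\ref{lmm:reflect}, each column $v$ of $A$ has $\|v\|\le1$ and $\|(I-\Pi)v\|\le\tau/2$. Split $A^*A=A^*\Pi A+A^*(I-\Pi)A$. Concavity of $\log\det$ then gives
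\[
r\log2\le\log\det(I+\tau^{-2}A^*\Pi A)+\tau^{-2}\operatorname{tr}A^*(I-\Pi)A\le\frac{2K}\tau\log\Big(1+\frac r{\tau^2}\Big)+\frac r4 .
\]
The claim follows because $\log2>1/4$.
\end{proof}

\subsection{Proof of polynomial learnability (Theorem~\ref{thm:hmm})}

\paragraph{Parameters.}
Put
\[
\delta=\frac\eps{10KL^4},\qquad\beta=\frac{\delta^2}{K^2},\qquad\gamma=\frac\beta{5TL},\qquad\eta=\frac\beta{5T^2LK^2}.
\]
Since $\sqrt{r_{\max}}/B=O\big(\sqrt{K\tau\log(eK/\tau)}/(\eta\gamma)\big)$, we can choose $\tau$ so that $7LT\sqrt{r_{\max}}/B\le\beta/5$. This also ensures $B\ge1$. Then choose $\xi$ so that
\[
\frac{2TK\sqrt\xi}{\eta\gamma\tau}\le\frac\beta5,\qquad TL\xi B\le\frac\beta5,\qquad L^4\xi B^2\le\frac\eps2 .
\]
All of these parameters can be taken inverse polynomial in $KLd/\eps$.

Every quantity estimated by the algorithm is determined by expectations of polynomially bounded statistics, and inverse polynomial accuracy in those expectations suffices. For Step 4 this follows from \eqref{eq:woodbury}. Hoeffding's inequality and a union bound show that, with polynomially many samples, all estimates in the first $r_{\max}$ rounds and in the final step below are accurate with probability at least $1-\eps$. We return $\tilde P=0$ if some $\hat\Gamma$ fails to be positive semidefinite or if the list exceeds $r_{\max}$. By Remark~\ref{rmk:eval}, the running time is polynomial.

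On the event of accurate estimates the algorithm stops, by Lemma~\ref{lmm:rounds}, and the hypothesis of Lemma~\ref{lmm:dual} then holds. That lemma and \eqref{eq:transfer} give $P(\mathcal E)\le\beta$. By \eqref{eq:track} and Lemma~\ref{lmm:stable},
\begin{equation}\label{eq:half}
\sum_{x\in\Sigma^T}\|\hat m(x)-m(x)\|\le\delta_0+K\sqrt\beta\le2\delta .
\end{equation}

\paragraph{Joining the two halves.}
Write a string of length $d$ as $(x,u,\overleftarrow{x'})$, where $x,x'\in\Sigma^T$, the arrow denotes reversal, and $u$ has length $i=d-2T\le4$. Let $N_u=D_{u_1}QD_{u_2}\cdots QD_{u_i}$, a contraction. By \eqref{eq:m},
\[
P(x,u,\overleftarrow{x'})=\ip{m(x)}{N_um(x')} .
\]
Each entry of $A^*N_uA$ is the expectation of a product of three factors: the indicator that the middle block equals $u$, a test applied to the symbols just before it, and a test applied in reverse to the symbols just after it. We can therefore find $W_u$ within $\xi$ of $A^*N_uA$ in operator norm. Define
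\[
\tilde P(x,u,\overleftarrow{x'})=\hat p(x)\,\hat p(x')\,\big(c_T(x)^\top W_u\,c_T(x')\big)_+
\]
if $x$ and $x'$ are both cheap, and $\tilde P=0$ otherwise. Using \eqref{eq:half}, $\sum_x\|m(x)\|\le K$, and $|c_T|\le B$ on cheap strings, we conclude that
\[
\|\tilde P-P\|_1\le L^4\big(2\delta(2K+2\delta)+\xi B^2\big)\le\eps .\tag*{\qed}
\]

\section{Regret bounds for Poisson means}\label{sec:regret}

\subsection{Proof of the regret bound with a training sample (Theorem~\ref{thm:eb})}

Let $\alpha\in(0,1/2)$ and $L=\lceil dh/\alpha\rceil+1$. The truncated counts $Y_t=\min\{X_t,L-1\}$ form an HMM with the same hidden chain. By Markov's inequality, some count is at least $L-1$ with probability at most $\alpha$. Apply Theorem~\ref{thm:hmm} with accuracy $\alpha$. Let $\tilde p(\vx)=\tilde P(\vx)$ if all $x_t\le L-2$, and $\tilde p(\vx)=0$ otherwise. With probability at least $1-\alpha$ we have $\|\tilde p-p_\pi\|_1\le2\alpha$. In analogy with \eqref{eq:bayes}, define
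\begin{equation}\label{eq:plugin}
\hat f_t(\vx)=\min\Big\{h,\ (x_t+1)\frac{\tilde p(\vx+\ve_t)}{\tilde p(\vx)}\Big\},
\end{equation}
with $\hat f_t(\vx)=0$ when $\tilde p(\vx)=0$. Lemma~\ref{lmm:plugin} in Appendix~\ref{app:poi} gives
\[
\Regret_\pi(\hat\vf)\le4dh^2\sqrt{2\alpha}+dh^2\alpha\le7dh^2\sqrt\alpha .
\]
Take $\alpha=(\eps/(7dh^2))^2$.\qed

\subsection{Proof of the regret bound for a single sequence (Theorem~\ref{thm:single})}

We train on windows drawn at random from the observed sequence. Without mixing, these windows need not resemble the stationary law. They do, however, resemble samples from \emph{some} stationary reversible model.

Fix integers $w$, $\ell\ge2w$ and $d>\ell$, and let $J=\lfloor(d-1)/\ell\rfloor$. Call a window of $w$ consecutive times \emph{admissible} if it lies inside one of the segments $\{j\ell+1,\dots,(j+1)\ell\}$, $0\le j<J$.

\begin{lemma}\label{lmm:windows}
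Suppose that the hidden chain is stationary and reversible with at most $k$ states. Draw $n+1$ admissible windows independently and uniformly. There is a random prior $\pi'\in\Rev_w(k,h)$ such that the restrictions of $(\vtheta,\vX)$ to these windows can be coupled with $n+1$ conditionally iid draws from the Poisson model with prior $\pi'$, with probability of disagreement at most
\[
\varrho=\frac{(n+1)^2}J+(n+1)\Big(\frac k{\sqrt J}+3w\sqrt{\frac{1+\log k}\ell}\Big).
\]
\end{lemma}

The proof is in Appendix~\ref{app:tech}.

\paragraph{The estimator.}
Let $n$ be the sample size of Theorem~\ref{thm:eb} for dimension $w$, $K=k$ and regret $\eps/4$. Train $\hat\vf$ on $n$ random admissible windows. Partition $\{1,\dots,d\}$ into consecutive blocks of length $w$, with an independent uniformly random shift. Apply $\hat\vf$ to each complete block, and estimate the at most $2w$ remaining means by zero.

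\paragraph{Its risk.}
Let $R_w\le wh^2$ be the Bayes risk for estimating $w$ consecutive means from their own counts, under the true prior. Consider one further uniform admissible window. Its unconditional law is the stationary one. Applying the true block Bayes rule to it, Lemma~\ref{lmm:windows} shows that the expected Bayes risk of $\pi'$ is at most $R_w+wh^2\varrho$. By the same lemma and Theorem~\ref{thm:eb}, the expected loss of $\hat\vf$ on this window is at most $R_w+\eps/4+2wh^2\varrho$.

Each window is a block of the partition with probability $1/w$, and at most $Jw+\ell$ windows are not admissible. Hence
\begin{equation}\label{eq:up}
\frac1d\EE\|\hat\vtheta-\vtheta\|^2\le\frac{R_w}w+\frac\eps4+h^2\Big(2\varrho+\frac w\ell+\frac{\ell+2w}d\Big).
\end{equation}

\paragraph{The risk of the oracle.}
Take $\lfloor d/w\rfloor$ disjoint blocks. For each block, reveal to the oracle the hidden states at its two ends, a variable with at most $k^2$ values. By the Markov property, the counts outside the block then carry no further information about its means. Lemma~\ref{lmm:side} in Appendix~\ref{app:poi} bounds the value of the revealed states, and gives
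\begin{equation}\label{eq:low}
\frac1d\EE\|\vf^*(\vX)-\vtheta\|^2\ge\frac{R_w}w-\frac{h^2w}d-\frac{4h^{3/2}(1+\log k)}{\sqrt w}.
\end{equation}

Choose $w$ so that the last term of \eqref{eq:low} is at most $\eps/4$. This determines $n$. Then choose $\ell$, and finally a lower bound on $d$, so that the remaining error terms in \eqref{eq:up} and \eqref{eq:low} sum to at most $\eps/2$. Each choice is polynomial in $kh/\eps$.\qed

\appendix

\section{Properties of Poisson mixtures}\label{app:poi}

\begin{lemma}\label{lmm:plugin}
Let $\pi$ be any prior on $[0,h]^d$, and let $\tilde p\ge0$ satisfy $\|\tilde p-p_\pi\|_1\le\alpha\le1$. The rule \eqref{eq:plugin} has regret at most $4dh^2\sqrt\alpha$.
\end{lemma}
\begin{proof}
Write $p=p_\pi$, and recall that $0\le f_t^*\le h$. We claim that
\[
p(\vx)\,|\hat f_t(\vx)-f_t^*(\vx)|\le(x_t+1)\,|\tilde p-p|(\vx+\ve_t)+h\,|\tilde p-p|(\vx).
\]
This is clear if $\tilde p(\vx)=0$. If the minimum in \eqref{eq:plugin} is the ratio, replace $p\hat f_t$ by $\tilde p\hat f_t$, at a cost of at most $h|\tilde p-p|$, and use \eqref{eq:bayes}. If the minimum is $h$, make the same replacement in the nonnegative quantity $ph-pf_t^*$, and use $h\tilde p(\vx)\le(x_t+1)\tilde p(\vx+\ve_t)$.

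Let $S=\lceil h/\sqrt\alpha\rceil$. Summing the claim over $x_t<S$, and using $\PP[X_t\ge S]\le h/S$, gives
\[
\EE|\hat f_t-f_t^*|\le(S+h)\alpha+h^2/S\le4h\sqrt\alpha .
\]
Multiply by $h$ and sum over $t$.
\end{proof}

\begin{lemma}\label{lmm:side}
Let $\vtheta\in[0,h]^w$, and let $U$ take at most $k^2$ values. Suppose that, given $(\vtheta,U)$, the counts $X_t\sim\Poi(\theta_t)$ are independent. Then observing $U$ in addition to $\vX$ lowers the Bayes risk by at most $4h^{3/2}\sqrt w\,(1+\log k)$.
\end{lemma}
\begin{proof}
Let $f_t=\EE[\theta_t\mid\vX]$, $f'_t=\EE[\theta_t\mid\vX,U]$ and $\lambda(\vx,u)=\log\PP[U=u\mid\vX=\vx]$. The decrease in risk is $\sum_t\EE(f'_t-f_t)^2$. Formula \eqref{eq:bayes} and its conditional version show that $\log(f'_t/f_t)=\lambda(\vX+\ve_t,U)-\lambda(\vX,U)$ wherever $f'_t>0$. The Poisson identity $\EE[\theta_t\lambda(\vX+\ve_t,U)]=\EE[X_t\lambda(\vX,U)]$ then yields
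\[
\sum_t\EE\Big[f'_t\log\frac{f'_t}{f_t}\Big]=\EE\Big[\lambda(\vX,U)\sum_t(X_t-\theta_t)\Big]\le\sqrt{wh}\,\big(\EE\lambda(\vX,U)^2\big)^{1/2}.
\]
Since $\PP[-\lambda(\vX,U)>2\log k+s]\le e^{-s}$, the last factor is at most $2(1+\log k)$. Finally, $\EE f'_t=\EE f_t$, and $a\log(a/b)-a+b\ge(a-b)^2/(2h)$ for $a,b\in[0,h]$.
\end{proof}

\section{Proof of technical results}\label{app:tech}

\subsection*{Proof of Lemma~\ref{lmm:stable}}

Let $\varphi_i$ be orthonormal eigenfunctions of $Q$, with eigenvalues $\lambda_i$. Both bounds are immediate for $t=0$, and so is the first for $t=1$. For $t\ge2$ write
\[
M_x=QNQD_{x_1},\qquad N=D_{x_t}Q\cdots QD_{x_2}.
\]
Expanding both outer copies of $Q$ gives $\|M_x\|_{\rm op}\le\sum_{i,j}|\lambda_i\lambda_j|\,|\ip{\varphi_i}{N\varphi_j}|$. By reversibility,
\[
\ip{\varphi_i}{N\varphi_j}=\EE\big[\varphi_i(Z_t)\varphi_j(Z_2)\indc{Y_2=x_2,\dots,Y_t=x_t}\big].
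\]
The absolute values of these numbers sum over $(x_2,\dots,x_t)$ to at most $\EE|\varphi_i(Z_t)\varphi_j(Z_2)|\le1$. Summing over $i,j$ and $x_1$ proves the first bound.

For the second, write $Y^-=(Y_{-t},\dots,Y_{-1})$. Then $m(x)=\sum_i\lambda_i\,\EE[\varphi_i(Z_{-1})\indc{Y^-=x}]\,\varphi_i$, and hence
\[
\sum_{x\in S}\|m(x)\|\le\sum_i|\lambda_i|\,\EE\big[|\varphi_i(Z_{-1})|\indc{Y^-\in S}\big]\le K\sqrt{P(S)}.\tag*{\qed}
\]

\subsection*{Proof of Lemma~\ref{lmm:windows}}

\paragraph{Conditioning on a skeleton.}
Condition on $S_j=Z_{j\ell+1}$, $0\le j\le J$. The contents of the $J$ segments are then independent, and the law of segment $j$ is a fixed function of $(S_j,S_{j+1})$. The $n+1$ windows fall in distinct segments except with probability $(n+1)^2/J$. Up to this error they are conditionally iid. Each is obtained by drawing a pair of endpoints from the empirical law $\hat\sigma$ of the pairs $(S_j,S_{j+1})$, filling in a segment, and choosing a uniform offset.

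Let $\mu_0$ be the empirical law of $S_0,\dots,S_{J-1}$. For states $z,z'$, the quantity $J(\hat\sigma(z,z')-\mu_0(z)Q^\ell(z,z'))$ is a sum of martingale differences with total variance at most $J\mu(z)Q^\ell(z,z')$. By Cauchy--Schwarz,
\[
\EE\sum_{z,z'}|\hat\sigma(z,z')-\mu_0(z)Q^\ell(z,z')|\le k/\sqrt J .
\]
So, at an expected cost of $k/\sqrt J$ per window, we may replace the law of a window by that of the chain $Q$ started from
\[
\bar\mu=\frac1{\ell'}\sum_{i=0}^{\ell'-1}\mu_i,\qquad \mu_i=\mu_0Q^i,\qquad \ell'=\ell-w+1\ge\ell/2 .
\]

\paragraph{Approximate detailed balance.}
Reversibility gives the identity
\[
\mathrm{KL}(\mu_i\|\mu)-\mathrm{KL}(\mu_{i+1}\|\mu)=\mathrm{KL}\big(\mu_i(z)Q(z,z')\,\big\|\,\mu_{i+1}(z')Q(z',z)\big),
\]
where the right side compares two laws of the pair $(z,z')$. The left sides sum over $i$ to at most $\mathrm{KL}(\mu_0\|\mu)$. By stationarity, $\EE\,\mathrm{KL}(\mu_0\|\mu)\le\sum_z\mu(z)\log(1/\mu(z))\le\log k$. Put $\sigma(z,z')=\bar\mu(z)Q(z,z')$ and $\upsilon=\|\sigma-\sigma^\top\|_1$. Pinsker's inequality, convexity, and $\|\bar\mu Q-\bar\mu\|_1\le2/\ell'$ give
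\[
\EE\upsilon\le\sqrt{2(\log k)/\ell'}+2/\ell' .
\]

\paragraph{An exactly reversible model.}
The symmetric law $(\sigma+\sigma^\top)/2$ defines a stationary reversible chain $(\mu',Q')$ with at most $k$ states. Let $\pi'$ be the prior that it drives, with the same laws $G_z$. Then
\[
\|\mu'-\bar\mu\|_1\le\upsilon/2,\qquad \sum_z\mu'(z)\,\|Q'(z,\cdot)-Q(z,\cdot)\|_1\le\upsilon .
\]
Coupling the two chains step by step shows that their window laws are within total variation distance $w\upsilon/2$. The expectation of this bound is at most $3w\sqrt{(1+\log k)/\ell}$. Summing the errors over the $n+1$ windows gives $\varrho$.\qed

\subsection*{Proof of Proposition~\ref{prop:hard}}

Let $h=4h_0$ with $h_0=\lceil C\log q\rceil$. Encode an example $(a,b)\in\{0,1\}^q\times\{0,1\}$ by the $q+2$ means $(h,h_0a_1,\dots,h_0a_q,b)$. Concatenate independent examples, starting at a uniformly random phase, to a polynomial length $d\ge q^4$. Simulate the Poisson counts and run the estimator with $\eps=1/q^2$. Clip its estimates of the labels to $[0,1]$, and accept with probability equal to their average squared error.

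If the labels are uniform, each label is independent of all counts but its own. The expected error per label is then at least $v_0$, the Bayes risk for a uniform bit $b$ observed through $\Poi(b)$.

If the labels are noisy parities, the means are driven by a stationary chain with at most $4(q+2)$ states, which record the position, the running parity and the current bit. A rule that knows the parity function can recover each marker $h$ and each bit $a_i$ by thresholding, with error probability at most $q^{-10}$. It can then estimate each label from its count together with the parity. Its risk per example is $v_1+o(1)$, where $v_1<v_0$ is an absolute constant. The assumed regret bound makes the estimator's expected error per label at most $v_1+o(1)+(q+2)\eps$. The advantage is therefore at least $v_0-v_1-o(1)$.\qed

\begin{thebibliography}{WOSVW05}\small
\bibitem[APS11]{APS11} Y.~Abbasi-Yadkori, D.~P\'al and C.~Szepesv\'ari. Improved algorithms for linear stochastic bandits. \emph{NeurIPS}, 2011.
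\bibitem[Ang87]{Ang87} D.~Angluin. Learning regular sets from queries and counterexamples. \emph{Inform. and Comput.}, 75, 1987.
\bibitem[CW26]{CW26} J.~Chen and Y.~Wu. Sharp regret-Hellinger bounds for Gaussian empirical Bayes via polynomial approximation. arXiv:2605.02070, 2026.
\bibitem[DGL17]{DGL17} Y.~De Castro, \'E.~Gassiat and S.~Le Corff. Consistent estimation of the filtering and marginal smoothing distributions in nonparametric hidden Markov models. \emph{IEEE Trans. Inform. Theory}, 63, 2017.
\bibitem[DK24]{DK24} I.~Diakonikolas and D.~M. Kane. Implicit high-order moment tensor estimation and learning latent variable models. arXiv:2411.15669, 2024.
\bibitem[FF26]{FF26} S.~Favaro and S.~Fortini. Merging of Bayes and quasi-Bayes empirical Bayes procedures for Poisson compound decisions. arXiv:2607.02340, 2026.
\bibitem[FSWW26]{FSWW26} Z.~Fan, Y.~Shen, H.~Wang and Y.~Wu. Empirical Bayes linear regression in high dimensions: method of moments and sub-linear sample complexity. arXiv:2608.16771, 2026.
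\bibitem[GH69]{GH69} D.~C. Gilliland and J.~F. Hannan. On an extended compound decision problem. \emph{Ann. Math. Statist.}, 40, 1969.
\bibitem[GKL24]{GKL24} K.~Gatmiry, J.~Kelner and H.~Lee. Learning mixtures of Gaussians using diffusion models. arXiv:2404.18869, 2024.
\bibitem[GLS25]{GLS25} N.~Golowich, A.~Liu and A.~Shetty. Provably learning from modern language models via low logit rank. Preprint, 2025.
\bibitem[HJW24]{HJW24} Y.~Han, T.~Jiang and Y.~Wu. Prediction from compression for models with infinite memory, with applications to hidden Markov and renewal processes. \emph{COLT}, 2024.
\bibitem[HKZ12]{HKZ12} D.~Hsu, S.~M. Kakade and T.~Zhang. A spectral algorithm for learning hidden Markov models. \emph{J. Comput. System Sci.}, 78, 2012.
\bibitem[HM26]{HM26} S.~Hundrieser and T.~Manole. Minimax optimality of the NPMLE for Gaussian mixtures in Hellinger distance. arXiv:2610.30109, 2026.
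\bibitem[HZ26]{HZ26} Q.~Han and C.-H. Zhang. Empirical Bayes for correlated Gaussian sequence model. arXiv:2607.03596, 2026.
\bibitem[Jae00]{Jae00} H.~Jaeger. Observable operator models for discrete stochastic time series. \emph{Neural Comput.}, 12, 2000.
\bibitem[JPTW23]{JPTW23} S.~Jana, Y.~Polyanskiy, A.~Teh and Y.~Wu. Empirical Bayes via ERM and Rademacher complexities: the Poisson model. \emph{COLT}, 2023. arXiv:2307.02070.
\bibitem[KPT26]{KPT26} B.~Kang, Y.~Polyanskiy and A.~Teh. Function estimation in the empirical Bayes setting. arXiv:2601.18689, 2026.
\bibitem[LM25]{LM25} A.~Liu and A.~Moitra. Model stealing for any low-rank language model. \emph{STOC}, 2025.
\bibitem[LSS01]{LSS01} M.~L. Littman, R.~S. Sutton and S.~Singh. Predictive representations of state. \emph{NeurIPS}, 2001.
\bibitem[MKKZ23]{MKKZ23} G.~Mahajan, S.~Kakade, A.~Krishnamurthy and C.~Zhang. Learning hidden Markov models using conditional samples. \emph{COLT}, 2023.
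\bibitem[MR06]{MR06} E.~Mossel and S.~Roch. Learning nonsingular phylogenies and hidden Markov models. \emph{Ann. Appl. Probab.}, 16, 2006.
\bibitem[OS73]{OS73} K.~Osterwalder and R.~Schrader. Axioms for Euclidean Green's functions. \emph{Comm. Math. Phys.}, 31, 1973.
\bibitem[PW21]{PW21} Y.~Polyanskiy and Y.~Wu. Sharp regret bounds for empirical Bayes and compound decision problems. arXiv:2109.03943, 2021.
\bibitem[Rob56]{Rob56} H.~Robbins. An empirical Bayes approach to statistics. \emph{Proc. Third Berkeley Symposium}, 1956.
\bibitem[SKLV17]{SKLV17} V.~Sharan, S.~Kakade, P.~Liang and G.~Valiant. Learning overcomplete HMMs. \emph{NeurIPS}, 2017.
\bibitem[SKLV18]{SKLV18} V.~Sharan, S.~Kakade, P.~Liang and G.~Valiant. Prediction with a short memory. \emph{STOC}, 2018.
\bibitem[WOSVW05]{WOSVW05} T.~Weissman, E.~Ordentlich, G.~Seroussi, S.~Verd\'u and M.~J. Weinberger. Universal discrete denoising: known channel. \emph{IEEE Trans. Inform. Theory}, 51, 2005.
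\end{thebibliography}

\end{document}
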